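\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\id{\mathrm{id}}

\begin{document}

\begin{center}
{\bf \Large A non-Stein long $\CC^2$ in a rational surface}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $X$ be a compact complex surface. A domain $D\subsetneq X$ is {\sl locally Stein}, or {\sl pseudoconvex}, if every point of $X$ has a neighborhood whose intersection with $D$ is Stein. The Levi problem asks what can prevent such a domain from being Stein. Levenberg and Yamaguchi \cite{ly} found the answer for domains with real-analytic boundary in a diagonal Hopf surface: the non-Stein ones are unions of compact curves and compact Levi-flat hypersurfaces. Miebach \cite{mi} treated smoothly bounded domains in primary Hopf surfaces, and Ivashkovych, Miebach and Shevchishin \cite{ims} recently treated arbitrary domains in the non-diagonal ones. Earlier results in this direction are due to Hirschowitz \cite{hi} for homogeneous manifolds, and to Diederich and Ohsawa \cite{do} for real-analytic boundaries in arbitrary surfaces.

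The non-Stein pseudoconvex domains in compact surfaces that we know from the literature, starting with those of Grauert \cite{gr}, all fail to be Stein for one of three reasons. They contain a compact curve, or they contain a compact Levi-flat hypersurface, or they have a pseudoconcave end, as the complement of an exceptional curve does. In each case some compact subset of $D$ has no Stein neighborhood in $D$. One may therefore hope for a classification like that of \cite{ly} in every compact surface. At the very least one would expect an increasing union of Stein domains in $X$ to be Stein, as it is in $\CC^2$ by the theorem of Behnke and Stein \cite{bs}. We show that this is false, even when $X$ is rational.

\begin{theorem}\label{main}
There exist a surface $X$, obtained by blowing up $\PP^2$ at $53$ distinct points, and domains $D_1\subset D_2\subset\cdots\subset X$, each biholomorphic to $\CC^2$, whose union $D$ has the following properties:
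\begin{enumerate}
\item[(1)] $D$ is locally Stein and dense in $X$;
\item[(2)] every plurisubharmonic function on $D$ is constant, and hence so is every holomorphic function.
\end{enumerate}
\end{theorem}

Every compact subset of $D$ lies in a copy of $\CC^2$ inside $D$, so none of the three obstructions is present. Nevertheless $D$ is not Stein, is not holomorphically convex, and has no plurisubharmonic exhaustion function.

An increasing union of copies of $\CC^2$ is called a {\sl long $\CC^2$}. It is the direct limit of a sequence of injective holomorphic maps $F_j:\CC^2\to\CC^2$. We say that it is of {\sl Wold type} if the $F_j$ can be chosen so that each image $F_j(\CC^2)$ is contained in $\CC^*\times\CC$ and is Runge in $\CC^*\times\CC$. Theorem \ref{main} is a consequence of the following embedding theorem.

\begin{theorem}\label{embed}
Every long $\CC^2$ of Wold type is biholomorphic to a dense open subset of a blow-up of $\PP^2$ at $53$ distinct points.
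\end{theorem}

Non-Stein increasing unions of Stein manifolds were discovered by Forn\ae ss \cite{fo1,fo2}; see Kusakabe and Ohsawa \cite{ko} for recent examples. Wold \cite{w2} constructed a non-Stein long $\CC^2$, and Boc Thaler and Forstneri\v c \cite{bf} constructed one of Wold type without nonconstant plurisubharmonic functions. These long $\CC^2$'s are abstract direct limits. The new assertion here is that they fit inside a compact surface. The $53$ points are obtained by a limiting process and depend on the manifold to be embedded. We have not tried to minimize their number.

\vspace{2mm}
The proof uses the fact that a rational surface may be a blow-up of $\PP^2$ in infinitely many ways. We approximate each $F_j$ by a Cremona transformation relating two such descriptions. The difficulty is that the same $53$ base points must serve for all $j$. We divide them into two sets of $25$ and one set of $3$. The three points are used to perform a quadratic transformation close to the identity, which is the source of the non-Runge behavior. Each set of $25$ points, when it lies in a certain special position, can be perturbed by an arbitrarily small amount so that its blow-up has a large automorphism group. This group can bring the other set of $25$ points exactly into the special position while hardly moving a given ball. The two sets thus restore each other in turn, and the process never runs out of base points.

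The automorphism groups that we use were introduced by Blanc \cite{bl}, and their dynamics is studied by Cantat and Dujardin \cite{cd}. The idea of extracting flows from a group of germs tangent to the identity is familiar from one-dimensional dynamics \cite{na}. The successive perturbation of the surface is in the spirit of the method of Anosov and Katok \cite{ak}.

\vspace{2mm}
Section 2 concerns isomorphisms between blow-ups of the plane. In section 3 we recall some approximation theorems and state two lemmas, whose proofs are postponed to Appendices A and B. Both theorems are proved in section 4.

\section{Properties of the surfaces $X_c$}

We use homogeneous coordinates $[x:y:z]$ on $\PP^2$ and identify $\CC^2$ with $\{z=1\}$. Let $\mathcal C_m$ be the manifold of ordered $m$-tuples of distinct points of $\PP^2$. For $c\in\mathcal C_m$ let $X_c$ be the blow-up of $\PP^2$ at the points of $c$. We regard $\PP^2\setminus c$ as an open subset of $X_c$. The surfaces $X_c$ are the fibers of a proper holomorphic submersion $\mathcal X\to\mathcal C_m$, where $\mathcal X$ is the blow-up of $\mathcal C_m\times\PP^2$ along its $m$ tautological sections.

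For $c,d\in\mathcal C_m$ the notation
$$g:c\to d$$
means that $g$ is a birational map of $\PP^2$ which induces an isomorphism $X_c\to X_d$. We denote this isomorphism by $g$ as well. Such maps can be composed and inverted. One can also carry additional points along. If $q$ is a tuple of distinct points outside $c$ at which $g$ is holomorphic, and if $g(q)$ lies outside $d$, then
\begin{equation}\label{carry}
g:(c,q)\to(d,g(q)).
\end{equation}

Our first lemma says that $g$ persists when its target is perturbed.

\begin{lemma}\label{stab}
Let $g:c\to d$. There exist a neighborhood $W$ of $d$ and holomorphic maps $\theta:W\to\mathcal C_m$ and $\Theta:\mathcal X|_W\to\mathcal X$ such that $\theta(d)=c$, $\Theta=g^{-1}$ on $X_d$, and $\Theta$ maps $X_e$ isomorphically onto $X_{\theta(e)}$ for every $e\in W$.
\end{lemma}

\noindent{\bf Proof.} Let $\rho:X_d\to\PP^2$ be $g^{-1}$ followed by the blow-down $X_c\to\PP^2$, and let $R_1,\dots,R_m$ be the curves contracted by $\rho$. The line bundles $\rho^*\mathcal O(1)$ and $\mathcal O(R_i)$ have no higher cohomology. They extend to $\mathcal X$, because the Picard group of $X_d$ is generated by the class of a line and the exceptional curves over $d$. By Grauert's semicontinuity and base change theorems, their sections extend to $\mathcal X|_W$ for a small neighborhood $W$ of $d$.

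After shrinking $W$ we thus obtain holomorphic maps $\rho_e:X_e\to\PP^2$ and disjoint smooth rational curves $R_{i,e}\subset X_e$, all depending holomorphically on $e$. Intersection numbers do not depend on $e$. Hence $\rho_e$ has degree one and contracts $R_{i,e}$ to a point $\theta_i(e)$. These points are holomorphic in $e$, and are distinct for $e$ near $d$. Since $X_e$ has Picard number $m+1$, the birational morphism $\rho_e$ consists of exactly $m$ blow-ups. It is therefore the blow-up of $\theta(e):=(\theta_1(e),\dots,\theta_m(e))$.

Under the map $\mathcal X|_W\to W\times\PP^2$ given by the $\rho_e$, the ideal of the graph of $\theta_i$ pulls back into the ideal of the smooth hypersurface $\bigcup_eR_{i,e}$. The two ideals agree on each fiber, so they are equal. The universal property of blowing up now gives $\Theta$. \hfill$\Box$

\vspace{2mm}
Inverting $\Theta$ on each fiber, we obtain the following consequence.
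\begin{enumerate}
\item[$(\star)$] Let $g:c\to d$, and let $K\subset\PP^2\setminus c$ be a compact set with $g(K)\subset\PP^2\setminus d$. If $e_n$ tends to $d$, then for large $n$ there are maps $g_n:c_n\to e_n$ such that $c_n$ tends to $c$ and $g_n$ tends to $g$ uniformly on $K$.
\end{enumerate}

We shall need one explicit example. Let $\ell$ be the line $\{x=0\}$, and put
$$E=\bigl((0,1),\,(0,-1),\,[0:1:0]\bigr)\in\mathcal C_3 .$$
For $t\in\CC^*$ define
\begin{equation}\label{tau}
\tau_t(x,y)=\Bigl(x-ty,\ y+\frac{t(1-y^2)}{x}\Bigr).
\end{equation}
The homogeneous components of $\tau_t$ are $x(x-ty)$, $xy+t(z^2-y^2)$ and $xz$. They form a basis of the conics through the three non-collinear points
$$E_t=\bigl((0,1),\,(0,-1),\,[t:1:0]\bigr).$$
So $\tau_t$ is a standard quadratic transformation. It contracts the lines $x=t(y+1)$, $x=t(y-1)$ and $\ell$ to the points
$$E'_t=\bigl((t,1),\,(-t,-1),\,[0:1:0]\bigr),$$
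and hence $\tau_t:E_t\to E'_t$. As $t$ tends to $0$, both $E_t$ and $E'_t$ tend to $E$, and $\tau_t$ tends to the identity locally uniformly on $\PP^2\setminus\ell$.

\section{Preliminary results}

Let $\mathcal P$ be a set of holomorphic maps from open subsets of $\CC^2$ to $\CC^2$. We call $\mathcal P$ a {\sl closed class} if it contains the identity, is closed under composition (on the set where the composition is defined), and contains every holomorphic map which, on each compact subset of its domain, is a uniform limit of members of $\mathcal P$.

For a holomorphic vector field $\xi$ and $t\in\mathbb R$, the flow $\exp t\xi$ is defined on the open set of points whose trajectories exist up to time $t$. Let $\mathfrak g(\mathcal P)$ be the set of polynomial vector fields $\xi$ on $\CC^2$ with $\exp t\xi\in\mathcal P$ for all real $t$. The following facts are standard.

\begin{lemma}\label{euler}
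\begin{enumerate}
\item[(1)] Let $\varepsilon_n>0$ tend to $0$, and let $F_n=\id+\varepsilon_n\xi+o(\varepsilon_n)$ uniformly on compact sets. For $t\ge0$, the $\lfloor t/\varepsilon_n\rfloor$-th iterate of $F_n$ tends to $\exp t\xi$ locally uniformly on the domain of $\exp t\xi$.
\item[(2)] If $\mathcal P$ is a closed class, then $\mathfrak g(\mathcal P)$ is a real Lie algebra.
\end{enumerate}
\end{lemma}

Part (1) is the convergence of Euler's method; see \cite[\S4.8]{f}. Part (2) follows by applying (1) to $\exp\varepsilon\xi\circ\exp\varepsilon\zeta$ and to the commutator of $\exp\sqrt\varepsilon\,\xi$ and $\exp\sqrt\varepsilon\,\zeta$.

We also use two known theorems.
\begin{enumerate}
\item[(AL)] (Anders\'en and Lempert \cite[Theorem 2.1]{al}.) A biholomorphic map from a ball onto a Runge domain in $\CC^2$ is a locally uniform limit of compositions of affine automorphisms and of {\sl overshears} $(x,y)\mapsto(x,e^{u(x)}y+v(x))$, where $u$ and $v$ are polynomials.
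\item[(W)] (Wold \cite[Theorem 1]{w1}.) There is a domain in $\CC^*\times\CC$, biholomorphic to $\CC^2$, which is Runge in $\CC^*\times\CC$ but not in $\CC^2$.
\end{enumerate}

The next lemma provides the special position of $25$ points mentioned in the introduction. Let $\Delta\subset\CC^*$ be a closed disk, with interior $\Delta^\circ$. A finite tuple of points of $\CC^2$ is {\sl $\Delta$-separated} if the $y$-coordinates of its points are pairwise distinct and belong to $\CC^*\setminus\Delta$.

\begin{lemma}\label{move}
There exist $\Lambda\in\mathcal C_{25}$, lying on the line at infinity, and a sequence $\Lambda_n$ tending to $\Lambda$ in $\mathcal C_{25}$, with the following property. Let $\Delta\subset\CC^*$ be a closed disk, and let $q,q'$ be $\Delta$-separated tuples of the same length. Then for large $n$ there are maps $g_n:\Lambda_n\to\Lambda_n$ and tuples $q_n$ such that
\begin{enumerate}
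\item[(1)] $q_n$ tends to $q$, $g_n$ is holomorphic at $q_n$, and $g_n(q_n)=q'$;
\item[(2)] $g_n$ tends to the identity uniformly on compact subsets of $\CC\times\Delta^\circ$.
\end{enumerate}
\end{lemma}

\noindent We prove this in Appendix A. It is important that the length of $q$ is unrestricted and that the equality in (1) is exact.

\begin{lemma}\label{long}
There is a long $\CC^2$ of Wold type on which every plurisubharmonic function is constant.
\end{lemma}

\noindent This is due to Boc Thaler and Forstneri\v c \cite[\S3]{bf}. Since we need the precise form of the maps $F_j$, we derive it from (W) in Appendix B by a variant of their argument.

\section{Construction of the embedding}

We first fix a configuration of $53$ points. For $P_1,P_2\in PGL_3(\CC)$ put
$$A=P_1(\Lambda),\qquad B=P_2(\Lambda),\qquad y_i=y\circ P_i^{-1}\ \hbox{ on }P_i(\CC^2).$$
We choose $P_1$ and $P_2$ so that:
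\begin{enumerate}
\item[(i)] $A$ and $B$ do not meet $\ell$;
\item[(ii)] the origin and the points of $B$ and $E$ lie in $P_1(\CC^2)$, and $y_1$ takes pairwise distinct nonzero values at them;
\item[(iii)] the origin and the points of $A$ and $E$ lie in $P_2(\CC^2)$, and $y_2$ takes pairwise distinct nonzero values at them.
\end{enumerate}
Each condition defines a nonempty Zariski open set of pairs $(P_1,P_2)$, so all three can be satisfied.

Let $\Delta_i\subset\CC^*$ be a small closed disk centered at $y_i(0)$. Choose a ball $U=\{p\in\CC^2:|p|<r\}$ with $\overline U\subset P_i(\CC\times\Delta_i^\circ)$ for $i=1,2$. Then choose open neighborhoods $N_A,N_B,N_E$ of $A,B,E$ so small that every $(a,b,e)\in N_A\times N_B\times N_E$ consists of $53$ distinct points outside $\overline U$, and that
$$P_1^{-1}(b,e)\ \hbox{is $\Delta_1$-separated},\qquad P_2^{-1}(a,e)\ \hbox{is $\Delta_2$-separated}.$$
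We set $A_n=P_1(\Lambda_n)$, $B_n=P_2(\Lambda_n)$ and
$$Z=\{A\}\times N_B\times N_E\subset\mathcal C_{53}.$$

Let $\Omega\subset U$ be open. A holomorphic map $F:\Omega\to U$ is {\sl admissible} if, for every $c\in Z$ and every compact set $K\subset\Omega$, there are maps $g_n:c_n\to d_n$, holomorphic near $K$, such that
$$\lim c_n=c,\qquad d_n\in Z,\qquad \lim g_n=F\ \hbox{ uniformly on }K.$$
Thus the source may be perturbed slightly, while the target must lie exactly in $Z$.

\begin{lemma}\label{compose}
A composition of admissible maps is admissible. A holomorphic map $\Omega\to U$ which is a uniform limit of admissible maps on each compact subset of $\Omega$ is admissible.
\end{lemma}

\noindent{\bf Proof.} The second statement follows by a diagonal argument. For the first, let $F$ and $G$ be admissible, let $c\in Z$, and let $K$ be a compact subset of the domain of $G\circ F$. Let $K'$ be a compact neighborhood of $F(K)$ in the domain of $G$.

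Choose $g:c'\to d$ with $d\in Z$, with $c'$ close to $c$, and with $g$ so close to $F$ on $K$ that $g(K)$ lies in the interior of $K'$. Since $d\in Z$, there are maps $h_n:e_n\to d_n$ with $d_n\in Z$, $\lim e_n=d$, and $\lim h_n=G$ on $K'$. By $(\star)$ there are maps $g_n:c_n\to e_n$ with $\lim c_n=c'$ and $\lim g_n=g$ on $K$. Then $h_n\circ g_n:c_n\to d_n$ tends to $G\circ g$ on $K$. As $c'$ and $g$ can be taken arbitrarily close to $c$ and $F$, the map $G\circ F$ is admissible. \hfill$\Box$

\vspace{2mm}
The two sets of $25$ points are used alternately in the proof of the next lemma.

\begin{lemma}\label{basic}
Let $\sigma$ be either a projective transformation sufficiently close to the identity, or the map $\tau_t$ with $t\ne0$ sufficiently small. Then $\sigma$ is admissible on the set $\Omega$ of points $p\in U$ at which it is holomorphic and $\sigma(p)\in U$.
\end{lemma}

\noindent{\bf Proof.} In both cases $\sigma:e\to e'$ for some $e,e'\in N_E$. By (i), $\sigma$ is close to the identity on fixed neighborhoods of the points of $A$ and $B$. Hence $\sigma(A)\in N_A$, and there is $b\in N_B$ with $\sigma(b)=B$. Fix $c=(A,b_0,e_0)\in Z$ and a compact set $K\subset\Omega$.

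\vspace{2mm}
\noindent{\it $1^{st}$ step. Bringing the second set of points to $B$.}

Apply Lemma \ref{move} in the chart $P_1$, with $q=(b_0,e_0)$ and $q'=(b,e)$. Using (\ref{carry}) and fixing a large $n$, we obtain
$$g:c'\to(A_n,b,e),$$
where $c'$ is as close to $c$ as we wish, $g$ is as close to the identity on $\overline U$ as we wish, and $\sigma(A_n)\in N_A$. By (\ref{carry}) again,
$$\sigma\circ g:c'\to d:=(\sigma(A_n),B,e').$$
We may assume that $g(K)\subset\Omega$, so that $\sigma\circ g$ maps $K$ into $U$.

\vspace{2mm}
\noindent{\it $2^{nd}$ step. Bringing the first set back to $A$.}

Apply Lemma \ref{move} in the chart $P_2$, with $q=(\sigma(A_n),e')$ and $q'=(A,E)$. This gives maps
$$h_k:d_k\to(A,B_k,E)$$
with $\lim d_k=d$ and $\lim h_k=\id$ on $\overline U$. For large $k$ the target belongs to $Z$. By $(\star)$ there are maps $G_k:c_k\to d_k$ with $\lim c_k=c'$ and $\lim G_k=\sigma\circ g$ on $K$. Hence
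$$h_k\circ G_k:c_k\to(A,B_k,E)$$
tends to $\sigma\circ g$ on $K$. Since $c'$ and $g$ were arbitrarily close to $c$ and to the identity, $\sigma$ is admissible. \hfill$\Box$

\vspace{2mm}
The following variant will make the image of the embedding dense. Let $V$ be the closed ball $\{|p|\le r/2\}$.

\begin{lemma}\label{dense}
There is an open ball $U'\Subset V^\circ$ centered at $0$ with the following property. Let $c\in Z$, and let $O_1,\dots,O_s\subset\PP^2\setminus c$ be nonempty open sets. Then there are maps $g_n:c_n\to d_n$ and points $p_{i,n}$ such that
$$\lim c_n=c,\quad d_n\in Z,\quad \lim g_n=\id\ \hbox{ on }\overline{U'},\quad \lim_n p_{i,n}\in O_i,\quad g_n(p_{i,n})\in V.$$
\end{lemma}

\noindent{\bf Proof.} Choose a closed disk $\Delta'\subset\Delta_1$ centered at $y_1(0)$ which does not contain the open set $y_1(V^\circ)$. Choose $U'$ so small that $y_1(\overline{U'})$ lies in the interior of $\Delta'$.

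Let $c=(A,b_0,e_0)$. There are points $p_i\in O_i$ and $p_i'\in V^\circ$ for which
$$q=(b_0,e_0,p_1,\dots,p_s)\quad\hbox{and}\quad q'=(B,E,p'_1,\dots,p'_s)$$
are $\Delta'$-separated in the chart $P_1$. Repeat the previous proof with $\sigma=\id$, using these tuples and the disk $\Delta'$ in the first step. The last $s$ points are not blown up. The resulting map $g$ is close to the identity on $\overline{U'}$ and sends points $\tilde p_i$, close to $p_i$, to $p_i'$. In the second step take $K=\overline{U'}\cup\{\tilde p_1,\dots,\tilde p_s\}$. Since $g(K)\subset U$, that step changes $g$ arbitrarily little on $K$. \hfill$\Box$

\vspace{2mm}
We now free the notion of admissibility from the ball $U$. Let $T_s$, $0\le s\le1$, be a path in $PGL_3(\CC)$ with $T_0=\id$. Subdividing the path and using Lemmas \ref{compose} and \ref{basic}, we see that
\begin{equation}\label{path}
T_1\ \hbox{is admissible on}\ \{p:T_s(p)\in U\ \hbox{for all }s\}.
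\end{equation}
In particular, for every $\lambda>0$ the dilation $p\mapsto\lambda p$ is admissible on $U\cap\lambda^{-1}U$.

For a holomorphic map $F:\Omega\to\CC^2$ on an open set $\Omega\subset\CC^2$, and for $\varepsilon>0$, put $F^\varepsilon(p)=\varepsilon F(p/\varepsilon)$. Let $\Omega'\Subset\Omega$ be open, and consider those $\varepsilon$ for which $\varepsilon\Omega'$ and $\varepsilon F(\Omega')$ are contained in $U$. If $F^\varepsilon$ is admissible on $\varepsilon\Omega'$ for one such $\varepsilon$, then it is for all of them, by conjugation with dilations. Let $\mathcal A$ be the set of maps $F$ for which this holds for every $\Omega'\Subset\Omega$. By Lemma \ref{compose}, $\mathcal A$ is a closed class.

\begin{lemma}\label{class}
The class $\mathcal A$ contains all affine automorphisms of $\CC^2$. It also contains every injective holomorphic map $F:\CC^2\to\CC^*\times\CC$ whose image is Runge in $\CC^*\times\CC$.
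\end{lemma}

\noindent{\bf Proof.} {\it $1^{st}$ step. Projective maps.}

If a path $T_s$ as above keeps $\overline{\Omega'}$ inside $\CC^2$, then $T_s^\varepsilon$ keeps $\varepsilon\Omega'$ inside $U$ for small $\varepsilon$. By (\ref{path}), $\mathcal A$ therefore contains the affine group, which is connected. For the same reason $\mathfrak g(\mathcal A)$ contains
$$\zeta=x\Bigl(x\frac{\partial}{\partial x}+y\frac{\partial}{\partial y}\Bigr),$$
whose flow $(x,y)\mapsto(x,y)/(1-tx)$ is projective.

\vspace{2mm}
\noindent{\it $2^{nd}$ step. For $\lambda\in\CC^*$, the automorphism $S_\lambda(x,y)=(x,y+\lambda/x)$ of $\CC^*\times\CC$ belongs to $\mathcal A$.}

By (\ref{tau}),
$$\varepsilon^{-1}\tau_{\varepsilon^2\lambda}(\varepsilon x,\varepsilon y)=\Bigl(x-\varepsilon^2\lambda y,\ y+\frac{\lambda(1-\varepsilon^2y^2)}{x}\Bigr).$$
On a given $\Omega'\Subset\CC^*\times\CC$ this map belongs to $\mathcal A$ for small $\varepsilon$, by Lemma \ref{basic}. It tends to $S_\lambda$ as $\varepsilon$ tends to $0$.

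\vspace{2mm}
\noindent{\it $3^{rd}$ step. Every biholomorphic map from a ball onto a Runge domain in $\CC^2$ belongs to $\mathcal A$.}

By the first two steps, $\mathcal A$ contains the maps $(x,y)\mapsto(x,y+v(x))$, where $v$ is a finite sum of terms $\lambda/(x-\mu)$. By Cauchy's formula such sums approximate any polynomial on any disk. So $\mathfrak g(\mathcal A)$ contains $v(x)\,\partial/\partial y$ for every polynomial $v$, together with all linear conjugates of these fields.

A divergence-free polynomial field has a polynomial Hamiltonian, which is a sum of constant multiples of powers of linear forms. By Lemma \ref{euler}, $\mathfrak g(\mathcal A)$ thus contains every divergence-free polynomial field $\xi$. For such a field,
$$\operatorname{div}[\xi,\zeta]=\xi(\operatorname{div}\zeta)=3\,\xi(x),$$
and $\xi(x)$ can be any polynomial. Hence $\mathfrak g(\mathcal A)$ contains all polynomial vector fields. In particular $\mathcal A$ contains the overshears, and the claim follows from (AL).

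\vspace{2mm}
\noindent{\it $4^{th}$ step. $F\in\mathcal A$.}

Let $W\subset\CC^2$ be a ball and take $\lambda>2\sup_{F(W)}|xy|$. The domain $W'=S_\lambda(F(W))$ is Runge in $\CC^*\times\CC$. So holomorphic functions on $W'$ are locally uniform limits of polynomials in $x$, $1/x$ and $y$. On $W'$ we have $|xy-\lambda|<\lambda/2$, and therefore
$$\frac1x=\frac{y}{\lambda}\sum_{k\ge0}\Bigl(1-\frac{xy}{\lambda}\Bigr)^k.$$
It follows that $W'$ is Runge in $\CC^2$. By the third step $S_\lambda\circ F|_W\in\mathcal A$, and composing with $S_{-\lambda}$ gives $F|_W\in\mathcal A$. Since $W$ was arbitrary, $F\in\mathcal A$. \hfill$\Box$

\vspace{3mm}
\noindent{\bf Proof of Theorem \ref{embed}.} Let $M$ be a long $\CC^2$ of Wold type, with charts $\iota_j:\CC^2\to M$ satisfying $\iota_j=\iota_{j+1}\circ F_j$. Replacing $\iota_j(p)$ by $\iota_j(R_jp)$ for a rapidly increasing sequence $R_j$, we may assume that $F_j(V)\subset U'$ and that the compact sets $M_j=\iota_j(V)$ exhaust $M$. By Lemma \ref{class} the new maps $F_j$ belong to $\mathcal A$. Hence each $F_j$ is admissible on a neighborhood of $V$.

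Fix a complete Riemannian metric on the total space $\mathcal X$ over $\mathcal C_{53}$. We shall construct maps $G_j:c_j\to d_j$ with $d_j\in Z$, starting from $c_1=d_1=(A,B,E)$ and $G_1=\id$. Since $U\subset X_{d_j}$, each $G_j$ defines a holomorphic embedding
$$\Psi_j=G_j^{-1}\circ\iota_j^{-1}:\ \iota_j(U)\to X_{c_j}\subset\mathcal X.$$

\noindent{\it Claim.} Given $G_j$ and $\varepsilon>0$, we can choose $G_{j+1}$ so that $\Psi_{j+1}$ is within $\varepsilon$ of $\Psi_j$ on $M_j$, and $\Psi_{j+1}(M_{j+1})$ is $\varepsilon$-dense in $X_{c_{j+1}}$.

\vspace{2mm}
To prove the claim, use admissibility to find $h_n:e_n\to d'_n$ with $\lim e_n=d_j$, $d'_n\in Z$, and $\lim h_n=F_j$ on a neighborhood of $V$. Since $F_j$ is injective, $h_n^{-1}\circ F_j$ tends to the identity on $V$. Let $\Theta$ be given by Lemma \ref{stab} for $G_j$. The isomorphisms
$$\Theta\circ h_n^{-1}:X_{d'_n}\to X_{\theta(e_n)}$$
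satisfy $\lim\Theta\circ h_n^{-1}\circ F_j=G_j^{-1}$ on $V$. Fixing a large $n$, we obtain $G':c'\to d'$ with $d'\in Z$ such that $G'^{-1}\circ F_j$ is within $\varepsilon/2$ of $G_j^{-1}$ on $V$.

Next choose small open sets $O_1,\dots,O_s\subset\PP^2\setminus d'$ such that, for any points $p_i\in O_i$, the set of points $G'^{-1}(p_i)$ is $\varepsilon/2$-dense in $X_{c'}$. Let $g_n$ and $p_{i,n}$ be given by Lemma \ref{dense} at $d'$, and let $\Theta'$ be given by Lemma \ref{stab} for $G'$. Then $\Theta'\circ g_n^{-1}$ tends to $G'^{-1}$ on the compact set $F_j(V)\subset U'$. Moreover, the image of $V$ under $\Theta'\circ g_n^{-1}$ contains the points $\Theta'(p_{i,n})$, which converge to an $\varepsilon/2$-dense subset of $X_{c'}$. As $\mathcal X\to\mathcal C_{53}$ is proper, these points are $\varepsilon$-dense in their own fiber for large $n$. The claim follows on taking $G_{j+1}^{-1}=\Theta'\circ g_n^{-1}$ with $n$ large.

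\vspace{2mm}
Apply the claim successively with numbers $\varepsilon_j$ satisfying $\varepsilon_{j+1}\le\varepsilon_j/2$. For $j\ge2$ we also take $\varepsilon_j$ so small that every holomorphic map $M_j^\circ\to\mathcal X$ within $2\varepsilon_j$ of $\Psi_j$ is injective on $M_{j-1}$. This is possible by the Cauchy estimates, because $\Psi_j$ is an embedding and $M_{j-1}\subset M_j^\circ$.

The maps $\Psi_j$ then converge locally uniformly to an injective holomorphic map $\Psi:M\to\mathcal X$. Its projection to $\mathcal C_{53}$ is the limit of the constants $c_j$, so it is a constant $c$. Thus $\Psi$ is an injective holomorphic map from the surface $M$ to the surface $X_c$, and hence a biholomorphism onto an open set.

Every point of $X_c$ is a limit of points of the fibers $X_{c_{j+1}}$. Each point of $X_{c_{j+1}}$ is within $\varepsilon_j$ of $\Psi_{j+1}(M_{j+1})$, and so within $2\varepsilon_j$ of $\Psi(M)$. Therefore $\Psi(M)$ is dense in $X_c$. \hfill$\Box$

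\vspace{3mm}
\noindent{\bf Proof of Theorem \ref{main}.} Apply Theorem \ref{embed} to the manifold of Lemma \ref{long}, and put $X=X_c$ and $D_j=\Psi(\iota_j(\CC^2))$. It only remains to check that $D$ is locally Stein. If $W\subset X$ is a coordinate ball, then $W\cap D_j$ is an intersection of two Stein open sets and so is Stein. By the Behnke--Stein theorem in $W$, the increasing union $W\cap D$ is Stein. \hfill$\Box$

\section{Appendix A: Proof of Lemma \ref{move}}

\noindent{\it $1^{st}$ step. The group $\Gamma$ and the points $\Lambda_n$.}

Let $C\subset\PP^2$ be the smooth cubic defined by
$$f=yz^2-x^3+2y^3.$$
The origin $o$ of $\CC^2$ is an inflection point of $C$, and we take it as the zero of the group law. The other points of $C$ are $a=[X:1:Y]$ with $Y^2=X^3-2$.

For such a point let $\sigma_a$ be the birational involution of $\PP^2$ which preserves a general line through $a$ and fixes the two other points in which that line meets $C$. We use the following facts from \cite[Proposition 12 and \S6]{bl}. If $a$ is not an inflection point, the base points of $\sigma_a$ are $a$ and the four points $b\in C$ with $2b=-a$. If one blows up all the base points of finitely many of these involutions, then each of them becomes an automorphism, which fixes the strict transform of $C$ pointwise.

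The point $T=[3:1:5]$ has infinite order by the Nagell--Lutz theorem, since $X(2T)=129/100$. Put
$$a_k=(2k+1)T,\qquad k=0,1,2,3.$$
Choose $a_4\in C$ so that $X(a_4)$ is not real and no nonzero multiple of $a_4$ lies in $\mathbb ZT$. The second condition excludes only countably many points. Write $a_k=[X_k:1:Y_k]$ and $\sigma_k=\sigma_{a_k}$.

In $C\otimes\mathbb Q$ the base points of $\sigma_k$ become $a_k$ and $-a_k/2$. These ten elements are distinct and nonzero, and no two of them add up to zero. Hence the five involutions have $25$ distinct base points, none of which is $o$, and no line through $o$ contains two of them. Let $\Sigma\in\mathcal C_{25}$ consist of these points. The group $\Gamma=\langle\sigma_0,\dots,\sigma_4\rangle$ acts on $X_\Sigma$ by automorphisms fixing $o$.

Let $\delta_n(x,y)=(nx,ny)$ and $\Lambda_n=\delta_n(\Sigma)$. Then $\Lambda_n$ tends to a tuple $\Lambda$ of $25$ distinct points on the line at infinity. For $\gamma\in\Gamma$ we have
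$$\gamma^{(n)}:=\delta_n\circ\gamma\circ\delta_n^{-1}:\ \Lambda_n\to\Lambda_n.$$

Let $\mathcal P$ be the set of holomorphic maps $F:\Omega\to\CC^2$ with the following property: for every compact $K\subset\Omega$, every $\varepsilon>0$ and all sufficiently large $n$, there is $\gamma\in\Gamma$ such that $\gamma^{(n)}$ is holomorphic near $K$ and within $\varepsilon$ of $F$ on $K$. This is a closed class. It contains the linear part at $o$ of each element of $\Gamma$.

Suppose that $\gamma(p)=p+\xi(p)+O(|p|^{m+1})$, with $\xi$ homogeneous of degree $m\ge2$. Then $\gamma^{(n)}=\id+n^{1-m}\xi+O(n^{-m})$ on compact sets. Applying Lemma \ref{euler} (1) to $\gamma^{(n)}$ and to its inverse, we get
\begin{equation}\label{lead}
\xi\in\mathfrak g(\mathcal P).
\end{equation}

\vspace{1mm}
\noindent{\it $2^{nd}$ step. The action of $\Gamma$ near $o$.}

Identify $a$ with the vector $(X,1,Y)$. For $v\in\CC^3$ the polynomial $f(v+\lambda a)$ has degree at most two in $\lambda$. Its constant term is $f(v)$, and the coefficient of $\lambda$ is
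$$Q(v)=-3Xx^2+z^2+6y^2+2Yyz.$$
The involution of the $\lambda$-line which fixes the two roots $\lambda_1,\lambda_2$ sends $0$ to $2\lambda_1\lambda_2/(\lambda_1+\lambda_2)=-2f(v)/Q(v)$. Hence $\sigma_a(v)=Q(v)v-2f(v)a$.

Put $w=f(x,y,1)$. Then $(x,w)$ are local coordinates at $o$ which agree with $(x,y)$ to first order, and
$$x\circ\sigma_a=x+\frac{2w(Yx-X)}{Q-2Yw}.$$
A nontrivial involution fixing $C$ pointwise acts by $-1$ on its normal bundle. So each $\gamma\in\Gamma$ has the form
\begin{equation}\label{form}
\gamma(x,w)=\bigl(x+w\,h_\gamma(x)+O(w^2),\ \pm w+O(w^2)\bigr),
\end{equation}
with the sign $+$ on the subgroup $\Gamma^+$ of words of even length. Since $y=O(x^3)$ on $C$, we find
$$h_{\sigma_k}(x)=-2X_k+2Y_kx-6X_k^2x^2+O(x^3).$$
By (\ref{form}), the map $\gamma\mapsto h_\gamma$ is additive on $\Gamma^+$, and
$$h_{\sigma_0\sigma_k}=h_{\sigma_k}-h_{\sigma_0},\qquad h_{\sigma_0\gamma\sigma_0}=-h_\gamma\quad(\gamma\in\Gamma^+).$$

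The four vectors $(X_k,Y_k,X_k^2)\in\mathbb Q^3$, $0\le k\le3$, are affinely independent. Otherwise a nonzero linear combination of $1,X,Y,X^2$ would vanish at $a_0,\dots,a_3$. Such a function on $C$ has a pole of order at most $4$ at $o$ and no other pole, so Abel's theorem would give $16T=a_0+\dots+a_3=0$, which is false. Consequently the $2$-jets of $h_{\sigma_0\sigma_k}$, $k=1,2,3$, form a basis of $\mathbb Q^3$. Clearing denominators, we find $\gamma_1,\gamma_2\in\Gamma^+$ with
$$h_{\gamma_1}=\nu_1x+O(x^3),\qquad h_{\gamma_2}=\nu_2x^2+O(x^3),\qquad \nu_1\nu_2\ne0.$$

\vspace{1mm}
\noindent{\it $3^{rd}$ step. Two vector fields in $\mathfrak g(\mathcal P)$.}

The form $\eta=dx\wedge dy/w$ has no zeros on $X_\Sigma$, and its only pole is a simple pole along the strict transform of $C$. Each $\gamma\in\Gamma$ therefore multiplies $\eta$ by a constant. Taking residues along $C$, which is fixed pointwise, shows that the constant is $1$.

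Let $\gamma\in\Gamma^+$ be of the form $\id+(\alpha,\beta)+\cdots$ in the coordinates $(x,w)$, with $\alpha,\beta$ homogeneous of degree $m\ge2$ and the remaining terms of higher order. By (\ref{form}), $w$ divides $\alpha$ and $w^2$ divides $\beta$. Now $\eta$ is a unit times $dx\wedge dw/w$, and the terms of degree $m-1$ in $\gamma^*\eta/\eta=1$ give
$$\alpha_x+\beta_w-\beta/w=0,\qquad\hbox{that is,}\qquad(\alpha/w)_x+(\beta/w)_w=0.$$
So $(\alpha,\beta)$ is the vector field
$$\xi_H=wH_w\frac{\partial}{\partial x}-wH_x\frac{\partial}{\partial w}$$
for a homogeneous polynomial $H$ of degree $m$. Since $w^2$ divides $\beta$, the polynomial $H$ is divisible by $w$. The coefficient of $x^{m-1}w$ in $H$ is the coefficient of $x^{m-1}$ in $h_\gamma$.

The maps $\gamma_1$ and $\gamma_2$ are tangent to the identity. The quadratic part of $\gamma_1$ is $\xi_{H_1}$, where
$$H_1=\nu_1xw+\kappa w^2$$
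for some constant $\kappa$. The quadratic part of $\gamma_2$ is a multiple of $w^2\partial/\partial x$. This field is invariant under the linear part $(x,w)\mapsto(x-2X_0w,-w)$ of $\sigma_0$. Hence $\gamma_3=\gamma_2\sigma_0\gamma_2^{-1}\sigma_0$ has no quadratic part. Since $h_{\gamma_3}=2h_{\gamma_2}$, its cubic part is $\xi_{H_2}$, where
$$H_2=2\nu_2x^2w+\kappa'xw^2+\kappa''w^3.$$

The leading nonlinear term of a germ tangent to the identity is unchanged by a change of coordinates tangent to the identity. From now on we may therefore write $y$ in place of $w$ in $\xi_H$, $H_1$ and $H_2$. By (\ref{lead}), both $H_1$ and $H_2$ belong to
$$\mathfrak h=\{H\in\CC[x,y]:\ \xi_H\in\mathfrak g(\mathcal P)\}.$$

\vspace{1mm}
\noindent{\it $4^{th}$ step. $\mathfrak h$ contains $y^3\CC[y]+xy^2\CC[y]$.}

By Lemma \ref{euler}, $\mathfrak h$ is a real Lie algebra under the bracket
$$\{H,H'\}=\xi_H(H')=y(H_yH'_x-H_xH'_y).$$
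The linear part of $\sigma_0\sigma_k$ is $(x,y)\mapsto(x+\mu_ky,y)$, with $\mu_k=2(X_0-X_k)$. This map and its inverse lie in $\mathcal P$ and preserve $dx\wedge dy/y$. So $\mathfrak h$ is invariant under the operators
$$L_kH=H(x+\mu_ky,y)-H(x,y).$$
We have
$$L_kH_2\in4\nu_2\mu_k\,xy^2+\CC y^3,\qquad L_1L_kH_2=4\nu_2\mu_1\mu_k\,y^3.$$
The number $\mu_1$ is real and nonzero, while $\mu_4$ is not real. Hence $\mathfrak h$ contains $\CC y^3$, and then also $\CC xy^2$. The assertion follows by induction from
$$\{H_1,y^j\}=-\nu_1j\,y^{j+1},\qquad\{H_1,xy^j\}=\nu_1(1-j)\,xy^{j+1}+2\kappa\,y^{j+2}.$$

\vspace{1mm}
\noindent{\it $5^{th}$ step. Moving the points.}

We claim that for any two $\Delta$-separated $s$-tuples $q,q'$ there is $F\in\mathcal P$ which equals the identity on $\CC\times\Delta^\circ$, is locally biholomorphic at the points of $q$, and sends $q$ to $q'$. Such maps can be composed, and the set of $\Delta$-separated $s$-tuples is connected. So it is enough to treat the case in which $q$ and $q'$ are both close to a given $\Delta$-separated tuple.

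Choose pairwise disjoint closed disks $\Delta^1,\dots,\Delta^s\subset\CC^*\setminus\Delta$ centered at the $y$-coordinates of that tuple. For small $\alpha_i,\beta_i\in\CC$ define
$$H=0\ \hbox{ near }\CC\times\Delta,\qquad H=\alpha_i\log y-\beta_ix\ \hbox{ near }\CC\times\Delta^i.$$
On $\CC\times\Delta^i$ we have $\xi_H=\alpha_i\,\partial/\partial x+\beta_iy\,\partial/\partial y$. Let $F$ be the time-one map of $\xi_H$, regarded as a field over the interiors of these $s+1$ disks. It is the identity on $\CC\times\Delta^\circ$, and near the $i$-th point of $q$ it is $(x,y)\mapsto(x+\alpha_i,e^{\beta_i}y)$. We choose $\alpha_i,\beta_i$ so that $F(q)=q'$.

The disks do not contain $0$ and their union has connected complement. By Runge's theorem in the variable $y$, the function $H$ is a locally uniform limit of polynomials in $y^3\CC[y]+xy^2\CC[y]$. The corresponding time-one maps belong to $\mathcal P$ by the fourth step, and they converge locally uniformly to $F$. So $F\in\mathcal P$, which proves the claim.

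By the definition of $\mathcal P$ and a diagonal argument, there are maps $g_n:\Lambda_n\to\Lambda_n$ converging to $F$ locally uniformly on its domain. This gives (2) of Lemma \ref{move}. Since $F$ is locally biholomorphic at the points of $q$, for large $n$ the equation $g_n(q_n)=q'$ has a solution $q_n$ tending to $q$. This gives (1). \hfill$\Box$

\section{Appendix B: Proof of Lemma \ref{long}}

By a {\sl cube} we mean a product of two closed squares in $\CC$. We write $\widehat K$ for the polynomial hull of a compact set $K\subset\CC^2$. Let $\psi:\CC^2\to\Omega$ be a biholomorphism onto the domain $\Omega$ given by (W).

\vspace{2mm}
\noindent{\it $1^{st}$ step. After interchanging the variables of $\psi$ if necessary, there are cubes $K'$ and $K''$ with disjoint $x$-projections such that $\psi(K'')\subset\widehat{\psi(K')}$.}

Since $\Omega$ is not Runge in $\CC^2$, the Oka--Weil theorem gives a cube $K$ for which $Y=\widehat{\psi(K)}$ is not contained in $\Omega$. The hull of a connected set is connected, so $Y\cap\Omega$ is not compact. Let $K'$ be a cube containing $K$ in its interior. Then there is a point $p\notin K'$ with $\psi(p)\in Y$.

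The set $\psi(K')$ contains all small translates of $\psi(K)$, so its hull contains a neighborhood of $\psi(p)$. We take for $K''$ a small cube centered at $p$. As $p\notin K'$, the projections of $K'$ and $K''$ to one of the two axes are disjoint.

\vspace{2mm}
\noindent{\it $2^{nd}$ step. Let $S\subset\CC$ be a finite union of disjoint closed squares, and let $L$ be one of the cubes forming $S\times S$. There is an automorphism $\Phi$ of $\CC^2$ such that $F=\psi\circ\Phi$ satisfies}
\begin{equation}\label{hull}
F(S\times S)\subset\widehat{F(L)}.
\end{equation}

By Runge's theorem, an overshear can approximate arbitrarily prescribed affine automorphisms of one variable over finitely many disjoint squares in the other variable. We perform three such operations. First we translate the columns of $S\times S$ in the $y$-direction, so that all the cubes have disjoint $y$-projections. Next we apply an affine map in $x$ to each cube separately. We arrange that the $x$-projections become pairwise disjoint, that the one coming from $L$ contains the $x$-projection of $K'$ in its interior, and that the others lie in the interior of the $x$-projection of $K''$. Finally we apply an affine map in $y$ to each cube, so that the image of $L$ contains $K'$ in its interior and the other images lie in the interior of $K''$.

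Let $\Phi$ be the composition of three overshears which approximate these operations closely on neighborhoods of the cubes. Then $\Phi(L)\supset K'$, and $\Phi$ maps the other cubes into $K''$. Now (\ref{hull}) follows from the first step.

\vspace{2mm}
\noindent{\it $3^{rd}$ step. The direct limit.}

Suppose that $F_1,\dots,F_{j-1}$ have been chosen. For $i\le j$ put $F_{ij}=F_{j-1}\circ\dots\circ F_i$, with $F_{jj}=\id$. Take a large fine grid of squares separated by narrow gaps. Its union $S_j$ can be chosen so that:
\begin{enumerate}
\item[(a)] for each $i\le j$, the set $\{p:|p|\le j,\ F_{ij}(p)\notin S_j\times S_j\}$ has Lebesgue measure less than $2^{-j}$;
\item[(b)] one of the cubes $L_j$ of $S_j\times S_j$ is contained in $F_{1j}(\{|p|<1/j\})$.
\end{enumerate}
Let $F_j$ be given by the second step for $S_j$ and $L_j$. Its image is $\Omega$. The direct limit $M$ of the maps $F_j$, with its charts $\iota_j$, is therefore a long $\CC^2$ of Wold type.

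Let $u$ be plurisubharmonic on $M$. Polynomial hulls and plurisubharmonic hulls coincide in $\CC^2$. Applying (\ref{hull}) to the function $u\circ\iota_{j+1}$ and using (b), we get
$$u\circ\iota_j\ \le\ \sup_{|p|<1/j}u(\iota_1(p))\qquad\hbox{on }S_j\times S_j.$$
By upper semicontinuity, the right side tends to $u(\iota_1(0))$. By (a) and the Borel--Cantelli lemma, it follows for each $i$ that $u\circ\iota_i\le u(\iota_1(0))$ almost everywhere on $\CC^2$. By the sub-mean value inequality this holds everywhere. Thus $u$ attains its maximum on the connected manifold $M$, and is constant. \hfill$\Box$

\end{document}
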